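# Freezing and aging of a recurrent random walk in random environment on the plane

Claude

*Autonomous unpublished manuscript*

**Summary.** We study the random walk on $\mathbb Z^2$ in the potential given by the discrete Gaussian free field, at inverse temperature $\beta$. It is the Euclidean counterpart of the recurrent walk on a tree driven by a multiplicative cascade. We obtain its scaling limit in the whole low temperature phase $\beta\ge2$. For $\beta>2$, the displacement at time $t$ is of order $t^{1/(2\beta)}(\log t)^{3/8}$, the walk is localized on finitely many sites, and it ages. The limit is a continuous Markov process which, at each fixed positive time, sits on an atom of the supercritical multiplicative chaos. At $\beta=2$ the order is $t^{1/4}(\log t)^{1/8}$, and there is no localization.

## 1. Introduction

A recurrent random walk in random environment can be much slower than simple random walk. On $\mathbb Z$ it moves logarithmically and localizes (Sinai [21], Golosov [16]). On a regular tree, Hu and Shi [18] found a polynomial subdiffusive regime, governed by Mandelbrot's cascade. Their conductances are exponentials of a branching random walk, and the Euclidean field with the same correlations is the planar free field. We study the walk in this planar environment at low temperature, where Castillo and Le Doussal [7] predicted a glassy phase.

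Let $\eta$ be the discrete Gaussian free field on $\mathbb Z^2$ with $\eta_0=0$, normalized by $\mathbf E(\eta_x-\eta_y)^2=2\log|x-y|+O(1)$. Given $\eta$, let $(X_t)$ start from $0$ and jump from $x$ to a neighbour $y$ at rate $e^{\beta(\eta_y-\eta_x)/2}$. Its invariant measure is $e^{\beta\eta_x}$ and its conductances are $e^{\beta(\eta_x+\eta_y)/2}$. We write $\mathbf P$ for the law of the environment, $P_\eta$ for the quenched law and $\mathbb P$ for the annealed law. The following is known about the jump chain of $X$.

**Theorem A (Biskup, Ding and Goswami [4]).** *The jump chain is almost surely recurrent. In probability, its quenched mean exit time from $[-N,N]^2$ is $N^{2+\beta^2/2+o(1)}$ if $\beta\le2$, and $N^{2\beta+o(1)}$ if $\beta\ge2$.*

That paper leaves open the upper bound on the displacement and the existence of a scaling limit. We assume from now on that $\beta\ge2$, and put
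$$a_N:=N^4(\log N)^{-1/2}\quad(\beta=2),\qquad a_N:=N^{2\beta}(\log N)^{-3\beta/4}\quad(\beta>2).$$
Let $M$ be the scaling limit of the invariant measure (Lemma 2.3). It is non-atomic if $\beta=2$ and purely atomic if $\beta>2$.

**Theorem 1.1.** *There are numbers $T_N$, with $c^{-1}a_N\le T_N\le c\,a_N$, such that the quenched law of $(N^{-1}X_{T_Nt})_{t\ge0}$ converges in distribution as $N\to\infty$, as a random probability measure on Skorokhod space. The limit is the law of a continuous Markov process $Y$ in a random environment. For $t>0$, the quenched law of $Y_t$ is absolutely continuous with respect to $M$. Under the annealed law, $Y$ is self-similar with index $1/(2\beta)$, and $Y_1\neq0$ almost surely.*

*In particular $X_t/N(t)$ converges in law to $Y_1$, where*
$$N(t)\asymp t^{1/4}(\log t)^{1/8}\quad(\beta=2),\qquad N(t)\asymp t^{1/(2\beta)}(\log t)^{3/8}\quad(\beta>2).$$

The second result shows that the dynamics freezes as soon as $\beta$ exceeds $2$.

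**Theorem 1.2.** (i) *If $\beta>2$, the walk is localized:*
$$\lim_{K\to\infty}\liminf_{t\to\infty}\mathbf E\Big[\max_{\#S\le K}P_\eta(X_t\in S)\Big]=1 .$$
(ii) *If $\beta>2$, the walk ages: for $\theta>1$,*
$$\lim_{K\to\infty}\limsup_{t\to\infty}\big|\mathbb P(|X_{\theta t}-X_t|\le K)-\mathcal A(\theta)\big|=0,\qquad \mathcal A(\theta):=\mathbb P(Y_\theta=Y_1).$$
*Moreover $\mathcal A(\theta)>0$, $\mathcal A(1+)=1$ and $\mathcal A(\infty)=0$.*

(iii) *If $\beta=2$, then $\max_xP_\eta(X_t=x)\to0$ in probability.*

**Remark.** (i) For $\beta>2$, Theorem 1.1 also holds for the jump chain (see the end of Section 4). This settles the displacement exponent expected in [4] in this phase.

(ii) The closest earlier results concern weak disorder. Ding and Wang [12] prove tightness for a regularized planar model. Armstrong, Bou-Rabee and Kuusi [1] prove convergence for a continuum model in every dimension $d\ge2$.

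(iii) For $\beta>2$, $Y$ is a planar analogue of the singular diffusion of Fontes, Isopi and Newman [15]. Cortines, Gold and Louidor [9] obtain a jump process as the limit of a time-changed *simple* random walk in the same landscape. In our model the conductances are large near the traps, which gives the traps positive capacity.

(iv) The change of the logarithmic exponent at $\beta=2$ reflects the change from $1/2$ to $3/2$ found by Hu and Shi [19] for branching random walks.

(v) We do not prove that $T_N/a_N$ converges, and we do not obtain almost sure asymptotics.

Several ideas are borrowed. Bounding a variance in terms of quantiles, and using conformal maps for crossing estimates, come from Ding, Dubédat, Dunlap and Falconet [11]. We combine them with hole filling and with superconcentration [8]. Proving uniqueness by improving optimal comparison constants is the strategy of Gwynne and Miller [17], adapted to quadratic forms in [1] and [20]; see also [2].

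Section 2 describes the environment, and Section 3 gathers some inequalities. Both theorems are proved in Section 4 from two results on the electrical network, Propositions 4.1 and 4.2. These are proved in Sections 5 and 6.

The letter $c$ stands for a positive finite constant, which may depend on $\beta$ and change from line to line. We write $B(x,r)$ for the open disc.

## 2. The environment

### 2.1. Decomposition into layers

Fix a smooth, radial, non-negative and positive definite function $\kappa$ on $\mathbb R^2$, with $\kappa(0)=1$ and support in $B(0,1/100)$. Let
$$L_\varepsilon(x):=\int_\varepsilon^1\kappa(x/r)\,\frac{dr}r,$$
which equals $-\log(|x|+\varepsilon)+O(1)$ for $|x|\le2$. Let $\zeta=(\zeta_k)_{k\ge0}$ be independent smooth centred Gaussian fields, $\zeta_k$ having covariance $\beta^2\int_{2^{-k-1}}^{2^{-k}}\kappa((x-y)/r)\,dr/r$.

For a kernel $K$, let $\|K\|$ be the infimum of $\sup_x|a_x|\,\sup_y|b_y|$ over all Hilbert space representations $K(x,y)=\langle a_x,b_y\rangle$. This is a norm. It dominates the supremum norm, and substitutions $x\mapsto f(x)$, $y\mapsto g(y)$ do not increase it.

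**Lemma 2.1.** *The norm of $L_\varepsilon(f(x)-g(y))-L_\varepsilon(x-y)$ is bounded uniformly in $\varepsilon$ in the following cases:*

(i) *$f$ and $g$ move each point by at most $c\varepsilon$;*

(ii) *$x,y$ range over a compact set, near which $f=g$ is holomorphic and injective.*

*Proof.* (i) We have $\kappa((x-y)/r)=\langle a_x,a_y\rangle$ with $|a_x|=1$ and $|a_x-a_y|\le c|x-y|/r$. So the norm is at most $\int_\varepsilon^1c\varepsilon r^{-2}dr$.

(ii) The function $t(x,y):=|f(x)-f(y)|/|x-y|$ is smooth and positive. The kernel equals $\Theta(x,y,(x-y)/\varepsilon)-\Theta(x,y,x-y)$, where $\Theta(x,y,w):=\int_1^{t(x,y)}\kappa(sw)\,ds/s$. After a cutoff in $(x,y)$, $\Theta$ is smooth and compactly supported. By Fourier inversion, both terms are mixtures, of bounded total mass, of kernels $e^{i\omega\cdot x}e^{i\omega'\cdot y}$. $\square$

We decompose $\eta$ by the method of Bauerschmidt [3]. The Fourier transform of $\kappa$ is $\psi(|\omega|)$, where $\psi\ge0$ is an even Schwartz function with spectrum in $[-1/100,1/100]$ and $\int_0^\infty t\psi(t)\,dt=2\pi$. For $\omega\in[-\pi,\pi]^2$, put $s(\omega):=4-2\cos\omega_1-2\cos\omega_2$, and define $\vartheta\in[0,\pi]$ by $\cos(\vartheta/2)=1-s(\omega)/8$. Let $\kappa_t$ be the function on $\mathbb Z^2$ with Fourier transform
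$$\hat\kappa_t(\omega):=t^2\sum_{m\in\mathbb Z}\psi\big(t(\vartheta-4\pi m)\big).$$
By Poisson summation, this is a polynomial in $s(\omega)$ of degree at most $t/50$, and it is $O(t)$ for $t\le1$. Moreover
$$\int_0^\infty\hat\kappa_t\,\frac{dt}t=2\pi\sum_m(\vartheta-4\pi m)^{-2}=\frac{2\pi}{s(\omega)},$$
which is the spectral density of $\eta$. Since $\vartheta\ge c|\omega|$ and $\vartheta=|\omega|+O(|\omega|^3)$, we have for $t\ge1$
$$\int_{\mathbb R^2}\big|\hat\kappa_t(\omega)\mathbf 1_{[-\pi,\pi]^2}-t^2\psi(t|\omega|)\big|\,(1+t^2|\omega|^2)\,d\omega\le ct^{-2}.\tag{2.1}$$

Let $N\ge100$ be real, $\varepsilon:=1/N$, and $2^{-n-1}<\varepsilon\le2^{-n}$. The *free field model* of mesh $\varepsilon$ consists of independent centred Gaussian layers $\zeta_k^\varepsilon$ on $\varepsilon\mathbb Z^2$, with covariances $\beta^2\int\kappa_{r/\varepsilon}((x-y)/\varepsilon)\,dr/r$. The integral runs over $(2^{-k-1},2^{-k}]$ for $0\le k<n$, and over $(0,2^{-n}]$ for $k=n$. Later layers vanish. The range $r>1$ defines a further independent field $\zeta_{-1}^\varepsilon$, with stationary increments and $\zeta^\varepsilon_{-1}(0)=0$.

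Functions on vertices are always extended bilinearly. We put
$$h:=\sum_{k\ge0}\zeta_k^\varepsilon,\qquad h_j:=\sum_{0\le k<j}\zeta_k^\varepsilon,\qquad H:=\zeta_{-1}^\varepsilon+h,$$
so that we may take $\beta\eta_{Nx}=H(x)-H(0)$. In Section 5 we also use the *smooth model* of mesh $2^{-n}$, whose layers are $\zeta_0,\dots,\zeta_{n-1}$. The notation $h$, $h_j$ applies to it as well, and $h_j$ also applies to $\zeta$.

By (2.1) and Lemma 2.1(i), the layers $k\ge0$ of both models have the following properties.

**(P1)** Their law is invariant under the symmetries of $\varepsilon\mathbb Z^2$. Layer $k$ has range of dependence at most $2^{-k}/50+3\varepsilon$. If $2^{-j}\ge100\varepsilon$, the layers $k\ge j$, dilated by $2^j$, form the model of mesh $2^j\varepsilon$.

**(P2)** Layer $k$ has bounded variance, and its increments have variance at most $c4^k|x-y|^2$.

**(P3)** As $\varepsilon\to0$, layer $k$ converges in law to $\zeta_k$, locally uniformly. Likewise $\zeta^\varepsilon_{-1}$ converges to a continuous field $\zeta_{-1}$.

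**(P4)** $\|\operatorname{Cov}h-\beta^2L_\varepsilon\|\le c$.

Consequently $h_j$ has covariance $\beta^2L_{2^{-j}}+O(1)$. Its oscillation on a disc of radius $c2^{-j}$ has bounded exponential moments of every order.

### 2.2. The invariant measure

Let $\eta^\ell$ be the free field in $(-\ell,\ell)^2\cap\mathbb Z^2$ with zero boundary values, and let $m_\ell:=2\log\ell-\frac34\log\log\ell$. We use the following results on its extremes.

**Fact 2.2.** (i) ([5] for $\beta=2$; [6, Theorem 2.6] for $\beta>2$.) *The measure $a_\ell^{-1}\sum_xe^{\beta\eta^\ell_x}\delta_{x/\ell}$ converges in law, vaguely on $(-1,1)^2$. Almost surely, the limit charges every non-empty open set, and it does not charge a given point. It is non-atomic if $\beta=2$ and purely atomic if $\beta>2$.*

(ii) ([13, Theorem 1.1].) *For every $s$,*
$$\lim_{K\to\infty}\limsup_{\ell\to\infty}\mathbf P\big(\exists x,y:\ K\le|x-y|\le\ell/K,\ \eta^\ell_x\wedge\eta^\ell_y\ge m_\ell-s\big)=0 .$$

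Define $\pi_N:=a_N^{-1}\sum_{y\in\varepsilon\mathbb Z^2}e^{H(y)}\delta_y$. Let $\pi_N^0$ be the same measure with $h$ in place of $H$.

**Lemma 2.3.** *The pair $((\zeta^\varepsilon_k)_{k\ge-1},\pi_N)$ converges in law to a limit $((\zeta_k)_{k\ge-1},M)$. The measure $M$ has the properties listed in Fact 2.2(i).*

*Proof.* Fix $R$ and let $\ell:=\lfloor RN\rfloor$. Let $\bar H$ be the mean of $H$ over the vertices of a unit square at distance one from $(-R,R)^2$. By the Gibbs–Markov property, inside the box,
$$H-\bar H=\beta\eta^\ell(N\cdot)+\varphi_N,\tag{2.2}$$
where $\varphi_N$ is discrete harmonic and independent of $\eta^\ell$. By the standard asymptotics of lattice Green functions, $\varphi_N$ converges in law, locally uniformly. Hence $\tilde\pi_N:=e^{-\bar H}\pi_N$ converges in law on $(-R,R)^2$.

Let $U$ be a linear combination of $\bar H$ and finitely many values of layers. By the Cameron–Martin formula, for bounded continuous $F$,
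$$\mathbf E[e^UF(\tilde\pi_N)]=\mathbf E[e^U]\;\mathbf E[F(e^{f_N}\tilde\pi_N)],\qquad f_N(y):=\operatorname{Cov}(U,H(y)-\bar H).$$
Layer $k$ contributes at most $c4^{-k}$ to the variance of $\bar H$. So (P1)–(P3) show that $\operatorname{Var}U$ converges, and that $f_N$ converges locally uniformly. These mixed transforms identify every joint subsequential limit. $\square$

**Lemma 2.4.** *The variables $\Pi_N:=\pi^0_N([0,1]^2)$ have bounded moments of order $1.25/\beta$.*

*Proof.* By Lemma 2.3, $(\Pi_N)$ is tight. Consider the model of mesh $2^{-j}/N$. The unit square contains at least $c4^j$ lattice translates $Q$ of $[0,2^{-j}]^2$ at mutual distance at least $2^{-j}$. Since $a_{2^jN}\le2^{2\beta j}a_N$,
$$\Pi_{2^jN}\ge2^{-2\beta j}\sum_Qe^{\inf_Qh_j}\,\Pi^{(Q)},$$
where the $\Pi^{(Q)}$ are independent copies of $\Pi_N$, independent of $h_j$.

Let $x_Q$ be a corner of $Q$. The sum $\sum_Qe^{h_j(x_Q)/\beta}$ has mean of order $2^{2.5j}$. Its second moment is at most $c2^{5j}$, because $|x|^{-1}$ is locally integrable.

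Call $Q$ typical if $h_j\in[0.9,1.05]\,\beta j\log2$ throughout $Q$. Under the law tilted by $e^{h_j(x_Q)/\beta}$, the square $Q$ is typical with probability tending to one. So the other squares contribute $o(2^{2.5j})$ to the mean. By the Paley–Zygmund inequality, with probability at least $c$ there are at least $c2^{1.45j}$ typical squares.

Suppose that $j$ is large and $\mathbf P(\Pi_N>K2^{1.1\beta j})\ge2^{-1.4j}$. Then $\Pi_{2^jN}>K$ with probability at least $c/2$. For large $K$ this contradicts tightness. Since $1.4/1.1>1.25$, the lemma follows. $\square$

## 3. Some elementary inequalities

A *network* is a square lattice of mesh $\varepsilon$ with conductances $c_e$. The network of a field $h$ has $c_e=e^{h(e)}$, where $h(e)$ is the value at the midpoint of $e$.

We regard edges as segments. Let $u$ be continuous on $\mathbb R^2$, with square-integrable derivative along edges. Its energy measure $\mu_u$ is $\varepsilon c_eu'(s)^2ds$ on the edge $e$, and its energy is $\mathcal E(u):=\mu_u(\mathbb R^2)$. We define $\mu_{u,v}$ and $\mathcal E(u,v)$ by polarization. Vertex functions have their usual energy, and the chain rule holds exactly.

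The extremal length $\mathcal L(\Gamma)$ of a family of paths is given by
$$\mathcal L(\Gamma)^{-1}:=\min\Big\{\sum_ec_e\rho_e^2:\ \rho\ge0,\ \sum_{e\in\gamma}\rho_e\ge1\text{ for all }\gamma\in\Gamma\Big\}.$$
For the paths joining a vertex to a set, it is the effective resistance. The reciprocal $\mathcal L^{-1}$ is subadditive under unions of families. If $\bigcup_i\gamma_i$ contains a member of $\Gamma$ whenever $\gamma_i\in\Gamma_i$, then
$$\mathcal L(\Gamma)^{1/2}\le\sum_i\mathcal L(\Gamma_i)^{1/2}.\tag{3.1}$$

For $r\ge100\varepsilon$ we define two quantities.

- $\operatorname{Cap}(x,r)$ is the least energy of a function equal to $1$ on $B(x,r)$ and to $0$ off $B(x,2r)$.
- $\operatorname{Cir}(x,r)$ is the extremal length of the circuits that surround $x$ in $\{2r<|y-x|<3r\}$.

Taking $\rho_e=\int_e|u'|$ shows that, for every $u$, one of these circuits satisfies
$$(\operatorname{osc}u)^2\le\operatorname{Cir}(x,r)\;\mu_u\big(B(x,3r)\setminus B(x,2r)\big).\tag{3.2}$$

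**Lemma 3.1.** *Let $\mathcal K\subset\mathbb R^I\setminus\{0\}$ be non-empty, closed and convex, with $I$ finite, and let $\mathcal Q(h):=\min_{\rho\in\mathcal K}\sum_ie^{h_i}\rho_i^2$. Let $h,h'$ be centred Gaussian vectors with $\|\operatorname{Cov}h-\operatorname{Cov}h'\|\le\sigma$. Then they can be coupled so that $\mathbf E|\log\mathcal Q(h)-\log\mathcal Q(h')|\le c(\sigma)$.*

*Proof.* Let $\rho^*$ be the minimizer for $h$, and put $p_i:=e^{h_i}(\rho_i^*)^2/\mathcal Q(h)$. For $\rho\in\mathcal K$ we have $\sum e^{h_i}\rho_i^*\rho_i\ge\mathcal Q(h)$. By the Cauchy–Schwarz inequality, for every vector $\xi$,
$$\Big(\sum p_ie^{-\xi_i}\Big)^{-1}\le\frac{\mathcal Q(h+\xi)}{\mathcal Q(h)}\le\sum p_ie^{\xi_i}.$$
So adding an independent centred Gaussian vector with bounded variances changes $\log\mathcal Q$ by a bounded amount in $L^1$.

A symmetric kernel $\langle a_i,b_j\rangle$ is the difference of the Gram matrices of $(a+b)/2$ and $(a-b)/2$. Hence $h+\xi$ and $h'+\xi'$ have the same law for two such vectors $\xi,\xi'$. $\square$

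**Lemma 3.2.** (i) *If $u$ is harmonic in $B(x,3r)$, then*
$$\mu_u(B(x,r))\le\big(2+2\operatorname{Cap}(x,r)\operatorname{Cir}(x,r)\big)\,\mu_u\big(B(x,3r)\setminus B(x,r)\big).$$
(ii) *Let $w\ge0$ be superharmonic in $B(x,6r)$. Suppose that $w\ge1$ on a connected part of the network joining $B(x,2r)$ to $\partial B(x,3r)$. Then, on $B(x,2r)$,*
$$w\ge\exp\big(-2\sqrt{\operatorname{Cap}(x,3r)\operatorname{Cir}(x,r)}\big).$$

*Proof.* (i) By the maximum principle, (3.2) bounds the oscillation of $u$ on $B(x,2r)$. Compare the energy of $u$ with that of $\chi a+(1-\chi)u$, where $\chi$ realizes $\operatorname{Cap}(x,r)$ and $a$ is a value of $u$ inside the circuit.

(ii) We may assume $w>0$. Let $\chi$ realize $\operatorname{Cap}(x,3r)$. The inequality $\mathcal E(w,\chi^2/w)\ge0$ gives $\int\chi^2d\mu_{\log w}\le4\mathcal E(\chi)$. Apply (3.2) to $\log w$. The resulting circuit meets $\{w\ge1\}$, and the minimum principle concludes. $\square$

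Put
$$r_j:=2^{-j},\qquad \mathcal S_J:=\{6J,6J+6,\dots,12J-6\},\qquad \mathcal X_J:=2^{-12J}\mathbb Z^2\cap B(0,J),\qquad p:=2^{-600}.$$
We only consider those $J$ for which $2^{-12J}\ge100\varepsilon$; for the layers $\zeta$ there is no restriction. An event is *$(x,j)$-local* if it is determined by the layers $k\ge j$ on $\{r_j/4<|y-x|<7r_j\}$.

**Lemma 3.3.** *There is a constant $A$ such that each of the following holds with probability at least $1-c2^{-J}$, simultaneously for all $x\in\mathcal X_J$.*

(i) *Among given $(x,j)$-local events, $j\in\mathcal S_J$, each of probability at least $1-p$, at most $J/20$ fail.*

(ii) *We have $|h_j(x)|\le Aj$ for all $j\in\mathcal S_J$. For all but $J/20$ of these $j$,*
$$|h_j(y)-h_j(y')|\le A(|y-y'|/r_j)^{1/2}\quad\text{on }B(x,7r_j).\tag{3.3}$$

*Proof.* (i) For fixed $x$ the events are independent, by (P1). The probability of failure is thus at most $\#\mathcal X_J\,2^Jp^{J/20}$.

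(ii) Let $V_k$ be the rescaled Hölder constant of layer $k$ on $B(x,7r_k)$. These variables are independent, and $\mathbf Ee^{V_k}\le c$ by (P2). The best constant in (3.3) is at most $\sum_{k<j}2^{(k-j)/2}V_k$. Its sum over $j\in\mathcal S_J$ is at most $3\sum_{k<12J}V_k$. Exponential Chebyshev inequalities, for this sum and for $h_j(x)$, complete the proof. $\square$

Suppose now that, for all $x$ and all meshes under consideration, the network of $h$ satisfies
$$\mathbf P\big(\max\{\operatorname{Cap}(x,1),\operatorname{Cap}(x,3),\operatorname{Cir}(x,1)\}>\Lambda_0\big)\le p,\tag{3.4}$$
with $\Lambda_0\ge2$. Put $\Lambda:=e^{3A}\Lambda_0$. Call $(x,j)$ *good* if $|h_j(x)|\le Aj$, if (3.3) holds, and if
$$\operatorname{Cap}(x,r_j)\vee\operatorname{Cap}(x,3r_j)\le\Lambda e^{h_j(x)},\qquad\operatorname{Cir}(x,r_j)\le\Lambda e^{-h_j(x)}.$$
Let $Z$ be the least integer such that, for all $J\ge Z$, every $x\in\mathcal X_J$ has at least $9J/10$ good scales in $\mathcal S_J$. By (P1) and Lemma 3.3,
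$$\mathbf P(Z>J)\le c2^{-J}.$$

**Lemma 3.4.** (i) *If $J\ge Z$, $|y|\le J-1$, and $u$ is harmonic in $B(y,4\cdot2^{-6J})$, then $\mu_u(B(y,2^{-12J}))\le e^{-cJ/\Lambda^2}\mathcal E(u)$.*

*Given $R$, $\delta$ and $Z_0$, there is $\rho>0$ such that the following hold when $|y|\le R$, $Z\le Z_0$ and $\varepsilon$ is small.*

(ii) *Let $w$ be superharmonic in $B(y,\delta)$, with oscillation at most one. Let $S$ be a path joining $B(y,\rho)$ to $\partial B(y,\delta)$. Then $w\ge\inf_Sw-\delta$ on $B(y,\rho)$.*

(iii) *Let $D$ be a disc, and let $v$ be a vertex function, bounded by one, which is harmonic at the vertices of $B(y,\delta)\cap D$. Then its oscillation on $B(y,\rho)$ exceeds its oscillation over the vertices of $B(y,2\delta)\setminus D$ by at most $c\delta$.*

*Parts* (ii) *and* (iii) *persist when the conductances are multiplied by $e^\varphi$, with $\rho$ depending also on a local bound for $|\varphi|$.*

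*Proof.* For (i) and (ii), iterate the two parts of Lemma 3.2 over the good scales of the point of $\mathcal X_J$ nearest to $y$. In (ii), each such scale multiplies $(\inf_Sw-\inf w)_+$, the second infimum being over the current disc, by at most $1-e^{-2\Lambda}$.

For (iii), suppose first that a vertex outside $D$ is very close to $y$. Let $a$ be the infimum of $v$ over the nearby vertices outside $D$. Then $v\wedge a$ is superharmonic, and we apply (ii) with a path outside $D$. We treat $-v$ in the same way.

Otherwise $v$ is harmonic in a smaller disc about $y$. By the maximum principle, each point near $y$ is joined to the boundary of that disc by a path on which $v$ does not decrease. Again (ii) applies. $\square$

## 4. Proof of Theorems 1.1 and 1.2

We state two results on the free field model.

**Proposition 4.1.** *Fix $r\ge1$. Uniformly in $x$ and in the mesh, the network of $h$ has tight $\operatorname{Cap}(x,r)$, and $\operatorname{Cir}(x,r)$ has bounded moments of every order.*

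In particular (3.4) holds with a fixed $\Lambda_0$, and $Z$ is tight.

Functionals $\mathcal E_n$ on $C_c(\mathbb R^2)$ are said to *$\Gamma$-converge* to $\mathcal E$ if two conditions hold. First, $\liminf\mathcal E_n(u_n)\ge\mathcal E(u)$ whenever $u_n\to u$ uniformly. Second, each $u$ has a *recovery sequence* $u_n\to u$ with $\mathcal E_n(u_n)\to\mathcal E(u)$. For networks we may always assume that $u_n$ vanishes wherever $u$ does. Indeed, we can compose $u_n$ with a smooth contraction which is close to the identity and vanishes near $0$.

**Proposition 4.2.** *Let $\mathcal E_N$ be the energy of the network of $H$. There are constants $\lambda_N\in[c^{-1},c]$ and a quadratic functional $\mathcal E$, measurable with respect to $(\zeta_k)_{k\ge-1}$ and positive on non-zero functions, with the following property. If the layers converge almost surely along a sequence $N\to\infty$, then $\mathcal E_N/\lambda_N$ almost surely $\Gamma$-converges to $\mathcal E$ along a subsequence.*

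We admit both propositions until Sections 5 and 6. Put
$$T_N:=a_N/\lambda_N,\qquad X^N_t:=N^{-1}X_{T_Nt}.$$
Then $X^N$ is the chain with conductances $e^{H(e)}/\lambda_N$ and reversible measure $\pi_N$. In this section, resistances refer to these conductances.

### 4.1. The resistance seen from the traps

Resistances from typical points are large. We show that they are bounded at the points carrying $\pi_N$, and that small scales contribute little.

For a vertex $y$ and $j\in\mathbb Z$, let $C_j(y)$ be the maximum of $\operatorname{Cir}(x,r_j)$ over $x\in\frac{r_j}{10}\mathbb Z^2\cap B(y,6r_j)$. Let $C_*(y)$ be the sum of the resistances of the edges within distance $2000\varepsilon$ of $y$. Define
$$\Delta(y,\varrho)^{1/2}:=C_*(y)^{1/2}+\sum_{j:\,100\varepsilon\le r_j\le\varrho}C_j(y)^{1/2}.$$

Given a unit vector $v$, take at scale $r_j$ the centre nearest to $y+5r_jv$. Consecutive centres are at a distance between $2r_j$ and $3r_j$, so the corresponding circuits intersect. By (3.1), $\Delta(y,\varrho)$ bounds the resistance from $y$ to the complement of $B(y,\varrho)$. This remains true if only the edges in $\{x:(x-y)\cdot v\ge-2\varepsilon\}$ may be used.

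**Lemma 4.3.** *For each integer $R\ge1$ there are tight variables $\xi_R=\xi_R(N)$ such that*
$$W(R,\varrho):=\sum_{|y|\le R}\pi_N(y)\Delta(y,\varrho)^{3/2}\le\xi_R\,\varrho^{c},\qquad200\varepsilon\le\varrho\le8R .$$

*Proof.* We may omit $\zeta^\varepsilon_{-1}$ and $\lambda_N$, which contribute tight factors. The finitely many terms with $j<0$ are tight by Proposition 4.1.

Let $j\ge0$, and cover $B(0,R)$ by $c4^j$ lattice translates $Q$ of $[0,r_j]^2$. By (P1), the contribution of $Q$ to $\sum_y\pi^0_N(y)C_j(y)^{3/2}$ is at most
$$\frac{a_{N2^{-j}}}{a_N}\;e^{-h_j(x_Q)/2+c\operatorname{osc}h_j}\;\Pi^{(Q)}\,\tilde C_Q^{3/2}.$$
Here the oscillation is taken within distance $30r_j$ of $Q$. The variable $\Pi^{(Q)}$ is a copy of $\Pi_{N2^{-j}}$, and $\tilde C_Q$ has bounded moments of every order.

We have $a_{N2^{-j}}/a_N\le c(1+j)^c2^{-2\beta j}$. Take $q:=1.2/\beta$, which is less than one. The last two factors are independent of $h_j$, so Lemma 2.4 and Hölder's inequality give
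$$\mathbf E\Big[\Big(\sum_{|y|\le R}\pi_N^0(y)C_j(y)^{3/2}\Big)^q\Big]\le c\,2^{j(2-2\beta q+\beta^2q^2/8+0.02)}=c\,2^{-j/5}.$$
The same computation at the last scale applies to $C_*$. We conclude by Markov's inequality and the triangle inequality in $L^3(\pi_N)$. $\square$

The Green function of the chain killed outside a disc of diameter $\varrho$ satisfies $G(x,y)\le G(y,y)\le\Delta(y,\varrho)$. So if the disc lies in $B(0,R)$, the mean exit time from it is at most
$$\pi_N(B(0,R))^{1/3}\,W(R,\varrho)^{2/3},\tag{4.1}$$
whatever the starting point.

Let $\tau_R$ be the exit time of $X^N$ from $B(0,R)$. Let $P^{N,R}_t$ be the semigroup killed at $\tau_R$, with generator $\mathsf L$. Every symmetric sub-Markovian semigroup satisfies $\|\mathsf LP_t\|_{L^3\to L^3}\le c/t$, with an absolute constant (Stein's interpolation argument, [22, Chapter III]). Writing $P_tf=-G\mathsf LP_tf$, we get
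$$\|P^{N,R}_tf\|_\infty\le ct^{-1}\,W(R,2R)^{2/3}\,\|f\|_{L^3(\pi_N)}.\tag{4.2}$$

### 4.2. Proof of Theorem 1.1

Fix a sequence $N\to\infty$. By Lemma 2.3, Skorokhod's theorem and Proposition 4.2, we may assume along a subsequence that the layers, $\pi_N$ and $\mathcal E_N/\lambda_N$ all converge almost surely. It suffices to show that the quenched laws converge in probability to a limit determined by $(\mathcal E,M)$.

The variables $Z$ and $\xi_R$, and the variable $Z'$ defined below, are tight. In Steps 1 and 2 we may therefore work along a random subsequence on which each of them is bounded.

*Step 1: no instantaneous exit.* We claim that for all $R$ and $\delta$,
$$\lim_{t\to0}\limsup_N\sup_{|y|\le R}P_{\eta,y}\big(X^N\text{ leaves }B(y,\delta)\text{ before time }t\big)=0.\tag{4.3}$$

Let $S:=\{r<|y-x|<2r\}$. For $y\in S$, let $R^*(y)$ be the resistance from $y$ to the complement of $B(x,6r)$, using only the edges in $\{r/2<|\cdot-x|<6.5r\}$. Let $U(x,r)$ be the average of $R^*$ over $S$ with respect to the invariant measure.

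For the field $h$, the variables $U(x,1)$ are tight, uniformly in $x$ and in the mesh. Indeed, the numerator is controlled by Lemma 4.3, with $v$ pointing away from $x$. The denominator is bounded below in probability by Lemma 2.3.

Lemma 3.3 now provides a tight $Z'$ with the following property. For $J\ge Z\vee Z'$, each $x\in\mathcal X_J$ has at least $J/2$ good scales at which
$$\operatorname{Cap}(x,3r_j)\,U(x,r_j)\le c.$$
For large $J$ and $|x|\le R+1$, this persists after multiplication by $e^{\zeta^\varepsilon_{-1}}/\lambda_N$.

Fix such a scale $r=r_j$ and a vertex $y\in B(x,2r)$. Let $g:=G(y,\cdot)$ be the Green function in $B(x,6r)$, and let $a$ be its maximum on $\partial B(x,3r)$. If $\chi$ realizes $\operatorname{Cap}(x,3r)$, then, in the network of $X^N$,
$$1=\mathcal E(\chi,g)=\mathcal E(\chi,g\wedge a)\le(\operatorname{Cap}(x,3r)\,a)^{1/2}.$$
The set $\{g\ge a\}$ is connected and contains $y$. So Lemma 3.2(ii) gives $g\ge c/\operatorname{Cap}(x,3r)$ on $B(x,2r)$.

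Let $\sigma$ be the time spent in $S$ before leaving $B(x,6r)$, and put $t_j:=\pi_N(S)/\operatorname{Cap}(x,3r)$. Starting from $y$, the mean of $\sigma$ is at least $ct_j$. From any starting point it is at most $\pi_N(S)U(x,r)\le c't_j$. Kac's moment formula and the Paley–Zygmund inequality yield $P_{\eta,y}(\sigma\ge ct_j)\ge c_1>0$, with $c_1$ independent of $J$.

For fixed $J$, the numbers $t_j$ stay bounded below, because $M$ charges open sets. We apply the Markov property at the successive exits from the $J/2$ discs. The limit in (4.3) is then at most $(1-c_1)^{J/2}$ for all large $J$, which proves the claim.

*Step 2: the killed processes.* Let $D:=B(0,R)$, $f\in C_0(D)$ and $\alpha>0$. The killed resolvent $u_N:=\int_0^\infty e^{-\alpha t}P_t^{N,R}f\,dt$ minimizes
$$\lambda_N^{-1}\mathcal E_N(u)+\int(\alpha u^2-2fu)\,d\pi_N$$
among functions vanishing at the vertices outside $D$.

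Its generator is bounded by $2\|f\|_\infty$ in $D$. By (4.1) and Lemma 4.3, on a small disc $u_N$ is uniformly close to a function that is harmonic in $D$ and vanishes outside $D$. By Lemma 3.4(iii), the $u_N$ are therefore asymptotically equicontinuous.

By $\Gamma$-convergence, every uniform limit minimizes $\mathcal E(u)+\int(\alpha u^2-2fu)\,dM$ over $C_0(D)$. This minimizer $R_\alpha f$ is unique, so $u_N\to R_\alpha f$ uniformly.

The operators $R_\alpha$ form a sub-Markovian resolvent on $C_0(D)$, and (4.3) gives $\alpha R_\alpha f\to f$ uniformly as $\alpha\to\infty$. By the Hille–Yosida and Trotter–Kato theorems [14, Chapter 1], $P_t^{N,R}$ converges to a Feller semigroup $P^R_t$. This semigroup is symmetric with respect to $M$.

*Step 3: removal of the killing.* Step 1 implies $\lim_{t\to0}\limsup_N\mathbb P(\tau_1\le t)=0$. We apply this at scale $RN$. Since $T_N/T_{RN}\le c/R$ for large $N$, we get
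$$\lim_{R\to\infty}\limsup_N\mathbb P(\tau_R\le t)=0\qquad\text{for every }t.\tag{4.4}$$
Hence the quenched finite-dimensional laws converge in probability. The limits are those of a Markov process $Y$ with semigroup $\sup_RP_t^R$, which does not explode when started from $0$. Tightness follows from (4.3), (4.4) and Aldous's criterion. The limit is continuous, since the jumps have size $1/N$.

*Step 4: properties of $Y$.* The bound (4.2) passes to the limit for continuous $f$. So the quenched law of $Y_t$ is absolutely continuous with respect to $M$, and in particular $Y_1\ne0$.

Suppose that $N'/N\to b\in(0,\infty)$. Any limit point $\gamma$ of $T_{N'}/T_N$ is such that $Y_{\gamma\,\cdot}$ and $bY$ have the same annealed law. This determines $\gamma=\gamma(b)$, because $Y$ is continuous, $Y_0=0$ and $Y_1\ne0$. The function $\gamma$ is multiplicative and comparable to $b^{2\beta}$, so $\gamma(b)=b^{2\beta}$.

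This proves self-similarity, and also $T_{N+1}/T_N\to1$. We finally let $N(t)$ be the largest integer with $T_N\le t$. $\square$

### 4.3. Proof of Theorem 1.2

Take $N=N(t)$, so that $t/T_N\to1$. By (4.2), for $s\ge1$ and every set $S\subset B(0,R)$ depending on the environment,
$$P_\eta(X^N_s\in S)\le P_\eta(\tau_R\le s)+c\,W(R,2R)^{2/3}\pi_N(S)^{1/3}.\tag{4.5}$$
If $\beta=2$, then $M$ has no atoms, so $\max_{|y|\le R}\pi_N(y)\to0$ in probability. With (4.4), this gives (iii).

Let $\beta>2$ and fix $\beta'\in(2,\beta)$. Use (2.2) in a box of side $4R$. Let $F_u$ be the set of vertices $y\in B(0,R)$ with $\eta^\ell_{Ny}\ge m_\ell-u$. By Fact 2.2(i) at $\beta'$, the sum $\sum_{|y|\le R}e^{\beta'(\eta^\ell_{Ny}-m_\ell)}$ is tight. Hence there is a tight variable $\xi$ such that
$$\#F_u\le e^{\beta'u}\xi,\qquad\pi_N(B(0,R)\setminus F_u)\le e^{-(\beta-\beta')u}\xi .$$
By (4.4) and (4.5), for large $R$ and then large $u$, the walk lies in $F_u$ at time $t$ with probability close to one. This proves (i).

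The same holds at time $\theta t$. So Fact 2.2(ii) gives
$$\lim_{K\to\infty}\limsup_{t\to\infty}\mathbb P\big(K<|X_{\theta t}-X_t|\le N/K\big)=0 .$$
Together with Theorem 1.1, this yields the limit in (ii).

The point $Y_1$ is almost surely an atom $x$ of $M$. For $R>|x|$, we have
$$P^R_s(x,\{x\})=\frac{\langle\mathbf 1_{\{x\}},P_s^R\mathbf 1_{\{x\}}\rangle_{L^2(M)}}{M(\{x\})}.$$
By the spectral theorem, this is positive and tends to one as $s\to0$. Thus $\mathcal A(\theta)>0$ and $\mathcal A(1+)=1$. Finally, by self-similarity,
$$\mathcal A(\theta)\le\mathbb P(|Y_1|>R)+\mathbb P(|Y_1|\le R\theta^{-1/(2\beta)}),$$
which gives $\mathcal A(\infty)=0$. $\square$

**Remark (discrete time).** Let $\beta>2$. The walk with unit jump rate has invariant measure $\sum_{y\sim x}e^{\beta(\eta_x+\eta_y)/2}$. The moment bound of Lemma 2.4 persists, by the inequality between geometric and arithmetic means.

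As above, the edges with both ends below $m_\ell-u$ carry negligible mass for large $u$. By Fact 2.2(ii), the other edges form a tight number of clusters of tight diameter. The positions, heights and shapes of these clusters converge jointly in law [6, Theorem 2.1]. So Fact 2.2(i) persists too, with atoms at the same places.

The proof of Theorem 1.1 therefore applies to this walk. The law of large numbers for the Poisson clock transfers the result to the jump chain.

## 5. Proof of Proposition 4.1

Consider the smooth model of mesh $2^{-n}$, $n\ge7$, on the torus $\mathbb R^2/\mathbb Z^2$, with periodized covariances. Let $\mathcal C_n$ be the least energy, over one period, of a vertex function with $u(x+e_1)=u(x)+1$ and $u(x+e_2)=u(x)$. Put
$$V_n:=\max_{7\le m\le n}\operatorname{Var}\log\mathcal C_m .$$

Let $\mathcal C_n^*$ be the analogous quantity in the direction $e_2$ for the dual lattice, with conductances $1/c_e$. It has the same law as $\mathcal C_n$. Summation by parts gives $\sum_e\nabla u(e)\nabla u^*(e^*)=1$ for the two minimizers, so $\mathcal C_n\mathcal C_n^*\ge1$. Therefore $\mathbf E\log\mathcal C_n\ge0$, and
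$$\mathbf P(\mathcal C_m<e^{-s})\le V_n/s^2,\qquad m\le n,\ s>0.\tag{5.1}$$

### 5.1. From the torus to annuli

We claim that, given $r\ge1$ and $\delta>0$, both models of mesh $\varepsilon\ge2^{-n}$ satisfy
$$\mathbf P\Big(\log\max\{\operatorname{Cap}(x,r),\operatorname{Cir}(x,r)\}>c\,(1+\sqrt{V_n})\Big)\le\delta,\tag{5.2}$$
with $c=c(r,\delta)$. This is clear when $\varepsilon$ is bounded below, so we assume that $\varepsilon$ is small.

Let $I$ be the energy of the equilibrium potential between the vertices of $B(x,1.1r)$ and those outside $B(x,1.9r)$. Then $I\ge\operatorname{Cap}(x,r)$. A current $I$ crosses every dual circuit in $\{1.2r<|y-x|<1.8r\}$ that surrounds $x$. Taking for $\rho$ the absolute current, we see that $I$ is at most the extremal length of these circuits in the dual network.

The dual network is the network of $-h$, and (P4) holds for $-h$. Circuits can be assembled from lengthwise crossings of finitely many rectangles. By (3.1), it suffices to prove (5.2) for the extremal length $\mathcal L(\mathcal R)$ of the lengthwise crossings of a fixed rectangle $\mathcal R$. We do this on any square lattice of mesh $\varepsilon$, for any Gaussian field $h'$ satisfying (P4).

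Choose $m\le n$ with $2^{-m}\le\varepsilon<2^{-m+1}$. The conductance $\mathcal C_m$ is at most the reciprocal extremal length of the paths crossing the strip $\{0\le x_1\le1/8\}$. Each such path crosses, in the short direction, one of finitely many rectangles of size $w\times3w$, where $w:=1/32$.

Divide the long sides of these rectangles into segments of length $\delta_1$. Sorting the crossings by their initial and final segments, we get families $\Gamma_1,\dots,\Gamma_k$, with $k=k(\delta_1)$, such that
$$\mathcal C_m\le\sum_i\mathcal L(\Gamma_i)^{-1}.$$
The covariances are non-negative, so the field is positively associated (Pitt's theorem). By (5.1), some $i$ satisfies
$$\mathbf P\big(\mathcal L(\Gamma_i)>ke^s\big)\le(V_n/s^2)^{1/k}.\tag{5.3}$$

Place the rectangle of $\Gamma_i$ as $[0,w]\times[0,3w]$. Let $a$ and $b$ be the points outside it at distance $\delta_1$ from the midpoints of the left and right segments. The map
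$$z\mapsto\log(z-a)-\log(b-z)$$
is holomorphic and injective near the rectangle. It sends the rectangle into $\{|\operatorname{Im}|<\pi\}$. It sends the two segments into $\{\operatorname{Re}\le-\log(w/2\delta_1)\}$ and $\{\operatorname{Re}\ge\log(w/2\delta_1)\}$ respectively.

Take $\delta_1$ small, depending only on $\mathcal R$, and compose with a similarity. We obtain a map $f$ that sends every path of $\Gamma_i$ through the middle half of $\mathcal R$ and beyond both of its ends.

Round the images of the vertices to the target lattice. Join the rounded ends of each edge $e$ by a path $\gamma_e$ of bounded length. Each target edge is used a bounded number of times. If $\rho'$ is admissible for $\mathcal R$, then $\rho_e:=\sum_{e'\in\gamma_e}\rho'_{e'}$ is admissible for $\Gamma_i$. Hence
$$\mathcal L(\Gamma_i)^{-1}\le c\min_{\rho'}\sum_{(e,e'):\,e'\in\gamma_e}e^{h(e)}(\rho'_{e'})^2 .$$

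Replacing $h(e)$ by $h'(e')$ turns the right side into at most $c\,\mathcal L(\mathcal R)^{-1}$. By Lemma 2.1 and (P4), the covariances of these two fields on pairs $(e,e')$ differ by a kernel of bounded norm. Lemma 3.1 and (5.3) now give (5.2).

### 5.2. The variance is bounded

Let $\Lambda_n$ be the constant $\Lambda$ of Section 3 for the smooth models of mesh at least $2^{-n}$. By (5.2), we can take
$$\log\Lambda_n\le c(1+\sqrt{V_n}).$$

Fix $m\le n$, and let $\nu$ be the normalized energy measure of the minimizer for $\mathcal C_m$. Then $\partial\log\mathcal C_m/\partial h(e)=\nu(e)$. Let $\nu^t$ be the same measure for the field $e^{-t}h+\sqrt{1-e^{-2t}}\,\tilde h$, where $\tilde h$ is an independent copy of $h$. The Gaussian covariance formula [8] gives $\operatorname{Var}\log\mathcal C_m=\sum_{k<m}v_k$, where
$$v_k:=\int_0^\infty e^{-t}\,\mathbf E\sum_{e,e'}\operatorname{Cov}(\zeta_k(e),\zeta_k(e'))\,\nu(e)\nu^t(e')\,dt .$$
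We bound $v_k$ in two ways.

First, Lemma 3.4(i), whose proof applies on the torus, gives with $J=\lfloor(k-7)/12\rfloor$
$$v_k\le c\,\mathbf E\max_y\nu(B(y,2^{-k}))\le c\,e^{-ck/\Lambda_n^2}.$$

Second, let $g$ be the $\nu$-mass of a square of side $3\cdot2^{-k}$, and let $g^t$ be its $\nu^t$-mass. Then $0\le g\le1$, and $\mathbf Eg\le c4^{-k}$ by translation invariance. Hypercontractivity yields
$$\mathbf E[gg^t]\le\|g\|_{1+e^{-t}}^2\le(\mathbf Eg)^{1+\tanh(t/2)}.$$
Summing over $4^k$ such squares,
$$v_k\le c\int_0^\infty e^{-t}4^{-k\tanh(t/2)}dt\le\frac c{k+1}.$$

We use the second bound for $k\le\Lambda_n^3$ and the first for larger $k$. This gives
$$V_n\le c+c\log\Lambda_n\le c+c\sqrt{V_n}.$$
Thus $\sup_nV_n<\infty$, and (5.2) proves tightness.

### 5.3. Moments

Let $2^{-K}\ge100\varepsilon$. Call $y\in2^{-K}\mathbb Z^2$ open if $\operatorname{Cir}(y,2^{-K})$, computed with the layers $k\ge K$, is below a large constant. This percolation is finitely dependent, with density close to one. By the Peierls argument, with probability at least $1-ce^{-c2^K}$ there is an open circuit in $\{2.3r<|y-x|<2.7r\}$ surrounding $x$.

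The small circuits around neighbouring sites intersect. So on this event, (3.1) gives
$$\operatorname{Cir}(x,r)\le c\,16^Ke^{\sup|h_K|},$$
the supremum being over $B(x,3r)$. At the last value of $K$, a single lattice circuit gives the same bound with $h$ in place of $h_K$, without any condition.

The $q$-th moments of these bounds are at most $e^{c(q)K}$. We decompose according to the first successful $K$ and apply the Cauchy–Schwarz inequality. $\square$

## 6. Proof of Proposition 4.2

Until the last paragraph, networks are those of the field $h$ in the free field model.

### 6.1. Limits of forms

A *form* is a vector space $\mathcal F\subset C_c(\mathbb R^2)$ together with finite signed measures $\mu_{u,v}$, symmetric and bilinear in $u,v\in\mathcal F$, with $\mu_u:=\mu_{u,u}\ge0$. We require two properties.

- $\mathcal F$ contains a cutoff function for every compact set inside every open set.
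- If $F$ is $C^1$ with $F(0)=0$, then $F(u_1,\dots,u_d)\in\mathcal F$ and $\mu_{F(u),v}=\sum_i\partial_iF(u)\,\mu_{u_i,v}$.

Then $\mathcal F$ is uniformly dense in $C_c$, and $\mu_u$ depends locally on $u$ modulo constants. So $\mathcal F_{\rm loc}(U)$ is defined for open $U$. We put $\mathcal E(u):=\mu_u(\mathbb R^2)$, and $\mathcal E:=\infty$ off $\mathcal F$. The form with measures $e^\varphi\mu_{u,v}$ is denoted by $e^\varphi\mathcal E$. A function $u$ is *harmonic* in $U$ if $\mathcal E(u,w)=0$ for all $w\in\mathcal F\cap C_c(U)$.

The identity
$$\mathcal E(g\cos su)+\mathcal E(g\sin su)=\mathcal E(g)+s^2\int g^2d\mu_u$$
shows that $\mathcal E$ determines $\mu$. Letting $s\to\infty$, it also shows that $\mathcal E'\le b\mathcal E$ implies $\mu'_u\le b\mu_u$.

Given forms $\mathcal E_n$, call a sequence $(w_n)$ *null* in $U$ if it tends to zero uniformly, with bounded energies and supports in a fixed compact subset of $U$. Call $(u_n)$ *optimal* in $U$ if it converges locally uniformly, has locally bounded energy measures, and satisfies $\mathcal E_n(u_n,w_n)\to0$ for every null sequence. The following lemma is in the spirit of [10].

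**Lemma 6.1.** *Let forms $\mathcal E_n$ $\Gamma$-converge to a functional $\mathcal E$ whose domain $\mathcal F$ contains cutoff functions. Then $\mathcal E$ is a form, and the following hold.*

(i) *Recovery sequences are optimal. If $(u_n)$ is optimal in $U$ with limit $u$, then $u\in\mathcal F_{\rm loc}(U)$ and $\mu^n_{u_n}\to\mu_u$ vaguely. If the $u_n$ are also harmonic, then so is $u$.*

(ii) *If $\varphi_n$ tends locally uniformly to a continuous $\varphi$, then $e^{\varphi_n}\mathcal E_n$ $\Gamma$-converges to $e^\varphi\mathcal E$.*

(iii) *$\mu_u(\{u=a\})=0$ for every $a$.*

*Proof.* The lower bound in $\Gamma$-convergence shows that $\mathcal F$ is stable under $C^1$ maps, so it is a dense algebra. Expanding $\liminf\mathcal E_n(u_n+tw_n)\ge\mathcal E(u)$ shows that recovery sequences are optimal. Conversely, an optimal sequence in $\mathbb R^2$ with supports in a fixed compact set is a recovery sequence, by convexity.

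Let $(u_n)$ be optimal, and let $w_n\to0$ locally uniformly with locally bounded energy. For $g\in\mathcal F\cap C_c(U)$ with recovery sequence $(g_n)$,
$$\int g_n\,d\mu^n_{u_n,w_n}=\mathcal E_n(u_n,g_nw_n)-\int w_n\,d\mu^n_{u_n,g_n}\to0 .$$
Thus $\mu^n_{u_n,w_n}\to0$ vaguely. This has two consequences. Optimal sequences are stable under $C^1$ maps, and two optimal sequences with the same limit have asymptotically equal energy measures.

In particular $\mathcal E$ is quadratic, and for recovery sequences
$$\int g_n\,d\mu^n_{u_n}=\mathcal E_n(u_n,g_nu_n)-\tfrac12\mathcal E_n(u_n^2,g_n)$$
converges. This defines $\mu_u$, and the chain rule passes to the limit. Multiplying by cutoffs and polarizing gives the rest of (i). Part (ii) follows from the vague convergence of $\mu^n_{u_n,w_n}$ to zero, and convexity.

For (iii), choose smooth contractions $F_k$ tending to the identity, with $F_k(0)=F_k'(a)=0$. A $\Gamma$-limit is lower semicontinuous, so
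$$\mathcal E(u)\le\liminf\mathcal E(F_k(u))\le\mathcal E(u)-\mu_u(\{u=a\}).\qquad\square$$

An *obstacle* $O$ assigns a compact interval $I_Q$, with rational endpoints, to each closed dyadic square $Q$ of some fixed side. Intervals of touching squares must intersect, and $I_Q=\{0\}$ for all but finitely many $Q$. The endpoints are called *levels*. We write $u\in O$ if $u(Q)\subset I_Q$ for all $Q$. There are countably many obstacles.

For a network of small mesh, let $m(O)$ be the least energy of a vertex function that takes values in $I_Q$ at the corners of all faces meeting $Q$. The minimizer is unique.

**Lemma 6.2.** *Let $\mathcal E_n$ be networks with mesh tending to zero, such that $m_n(O)\to m(O)\in[0,\infty]$ for all $O$. Then $\mathcal E_n$ $\Gamma$-converges to $\mathcal E(u):=\sup_{O\ni u}m(O)$. If moreover $Z\le Z_0$ along a subsequence, then the following hold.*

(i) *$\mathcal E$ is a form, and it is positive on non-zero functions.*

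(ii) *$m(O)=\min_O\mathcal E<\infty$. The minimum is attained at a uniform limit of discrete minimizers, which is harmonic wherever its value is not a level.*

(iii) *The functions harmonic for $e^\varphi\mathcal E$ in $U$, with energy at most one there, are equicontinuous on compact subsets of $U$. The modulus depends only on $U$, the compact set, $Z_0$ and $\sup|\varphi|$.*

*The first assertion also holds for forms $\mathcal E_n$, with $m_n(O):=\min_O\mathcal E_n$.*

*Proof.* Let $u_n\to u\in O$. Compose $u_n$ with a smooth monotone map, of Lipschitz constant $1+o(1)$, that collapses a small neighbourhood of each level onto that level. The result is admissible, so $\liminf\mathcal E_n(u_n)\ge m(O)$. Minimizers for obstacles containing $u$, with shrinking intervals, provide a recovery sequence. This proves the first and last assertions.

We next study a discrete minimizer $u$, in a disc much smaller than the squares. The faces meeting a square $Q$ form a connected set that leaves the disc. So a cluster of $\{u\ge u(y)\}$ contained in the disc could be lowered to the largest neighbouring value without violating any constraint. This is impossible, so $u$ satisfies the maximum principle, and likewise the minimum principle.

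The intervals relevant to the disc intersect pairwise, so they have a common point $a$. They also meet the range of $u$ inside a given circuit whenever they constrain $u$ there. So the constant in the proof of Lemma 3.2(i) can be chosen admissible. Therefore **Lemmas 3.2(i) and 3.4(i) hold for minimizers**, at all small scales.

The functions $u\wedge a$ and $-(u\vee a)$ are superharmonic in the disc. For nearby vertices $y,y'$, apply Lemma 3.4(ii) to the first function along a path from $y$ in $\{u\ge u(y)\}$. Apply it to the second along a path from $y'$ in $\{u\le u(y')\}$. Adding the two inequalities gives $u(y')\ge u(y)-c\delta$. So the minimizers are asymptotically equicontinuous along the subsequence.

For an obstacle describing a cutoff, $m(O)$ is finite: take the maximum of finitely many cutoffs at good scales. A limit of minimizers is then a cutoff in $\mathcal F$, and Lemma 6.1 applies. By density and the collapsing map, every obstacle contains an element of $\mathcal F$. Part (ii) follows.

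If $m(O)=0$, then (3.2) and the maximum principle force the minimizers to tend to zero. So $0\in O$, which proves (i).

For (iii), we absorb $\varphi$ into the networks and multiply $u$ by a cutoff. Let $D$ be a disc with closure in $U$. Let $u_n$ be vertex functions forming a recovery sequence for $u$, and let $v_n$ be their harmonic replacements in $D$. By Lemma 3.4(iii), a subsequence of $(v_n)$ converges uniformly, to $v$ say. Then
$$\mathcal E_n(u_n-v_n)=\mathcal E_n(u_n,u_n-v_n)\to\mathcal E(u,u-v)=0 .$$
Hence $v=u$, and $v_n$ has energy at most $1+o(1)$ in $D$. Now (3.2) at a good scale bounds the oscillation of $v_n$, and Lemma 3.4(iii) gives the modulus. $\square$

### 6.2. Subsequential limits

**Lemma 6.3.** *Every sequence of meshes tending to zero has a subsequence, and measurable functions $\Psi_O$, with the following property. In every coupling in which the layers converge to $\zeta$ in probability, $m_n(O)\to\Psi_O(\zeta)$ in probability. The function $\Psi_O$ depends only on the layers near the squares where $I_Q\neq\{0\}$.*

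*Proof.* Let $F_n:=m_n(O)/(1+m_n(O))$. Its derivative in $h(e)$ is at most the normalized energy $\nu(e)$ of the minimizer. By the Gaussian Poincaré inequality and Lemma 3.4(i), for large $K$,
$$\mathbf E\big(F_n-\mathbf E[F_n\mid h_K]\big)^2\le c\sum_{k\ge K}\mathbf E\max_y\nu(B(y,4\cdot2^{-k}))\le c\,2^{-cK},$$
the sum being over the non-zero layers.

We have $\mathbf E[F_n\mid h_K]=\Phi_{n,K}(h_K)$, where $\Phi_{n,K}$ is bounded and $1$-Lipschitz for the supremum norm near the relevant squares. By the Arzelà–Ascoli theorem, along a subsequence $\Phi_{n,K}\to\Phi_K$ uniformly on compact sets, for all $K$ and $O$. Then $F_n$ converges in probability to the $L^2$ limit of $\Phi_K(\zeta_0+\dots+\zeta_{K-1})$. $\square$

Let $\mathfrak S$ be the set of random forms $\mathcal E=\Psi(\zeta)$ obtained in this way. By Fatou's lemma, $\mathcal E$ is a limit of networks with $Z\le Z_0$ with probability at least $1-c2^{-Z_0}$. So Lemma 6.2 applies almost surely. We record three properties.

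**(a)** $\Psi$ commutes with translations and quarter turns. To see this, apply Lemma 6.3 to the coupling transformed by lattice symmetries that converge to the given one.

**(b)** The form $e^{-h_j}\mathcal E$, dilated by $2^j$, equals $\Psi^{(j)}$ evaluated at the dilated layers $k\ge j$, for some $\Psi^{(j)}\in\mathfrak S$. This follows from (P1), Lemma 6.1(ii) and Lemma 6.3.

**(c)** Every sequence in $\mathfrak S$ has a subsequence that almost surely $\Gamma$-converges to an element of $\mathfrak S$. This follows from a diagonal choice of meshes and Lemmas 6.3 and 6.2.

Events below that quantify over functions are analytic or co-analytic, hence universally measurable.

### 6.3. Any two limits are comparable

Let $\mathcal E,\mathcal E'\in\mathfrak S$ be built on the same $\zeta$. Fix an obstacle $O$ and a typical realization. For each of the two approximating sequences, pass to a subsequence along which $Z$ is bounded and the good pairs stabilize for every $J$. Let $u$ be a limit of minimizers for the first sequence.

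For large $J$, and $(x,j)$ good for that sequence, (3.2) and Lemma 3.2(i) give, with $r=r_j$,
$$\big(\operatorname{osc}_{B(x,2r)}u\big)^2\le\Lambda e^{-h_j(x)}\mu_u(B(x,4r)),\tag{6.1}$$
$$\mu_u(B(x,r))\le(2+2\Lambda^2)\,\mu_u(\{r\le|y-x|\le3r\}).\tag{6.2}$$

For $\alpha>0$, let $\nu$ be the sum of $\mu_u$ and $\alpha$ times Lebesgue measure on the unit neighbourhood of $\operatorname{supp}u$. Call $(x,j)$ *doubling* if
$$\nu(B(x,16r_j))\le d_0\,\nu(B(x,r_j/4)),\qquad d_0:=2^{500}.$$
For $x$ near $\operatorname{supp}u$, the product of these ratios over $j\in\mathcal S_J$ telescopes. It is at most $2^{25J}$ for large $J$. So all but $J/20$ scales are doubling.

Hence every such $x\in\mathcal X_J$ has a scale that is doubling and good for both sequences. By Vitali's lemma, $\operatorname{supp}u$ is covered by discs $B(x_i,s_i)$ at such scales, with the discs $B(x_i,s_i/4)$ disjoint.

Let $o_i$ be the oscillation of $u$ on $B(x_i,2s_i)$. Let $\chi_i$ realize $\operatorname{Cap}(x_i,s_i)$ in the second network. On that network, let $d$ be the path distance with density $\max_io_i|\chi_i'|$. Following a path through its successive exits from the discs $B(x_i,2s_i)$, we find
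$$|u(y)-u(y')|\le d(y,y')+\max_io_i .$$
So the function $\inf_y\{u(y)+d(y,\cdot)\}$ is within $\max_io_i$ of $u$. By (6.1), its energy is at most
$$\sum_io_i^2\operatorname{Cap}(x_i,s_i)\le(\Lambda^2+o(1))\sum_i\mu_u(B(x_i,4s_i))\le(\Lambda^2+o(1))\,d_0\,\nu(\mathbb R^2).$$

We cut off the small values of this function by a contraction, so that it has compact support, and extend it to the plane. Letting $J\to\infty$ and then $\alpha\to0$ gives $\mathcal E'(u)\le\Lambda^2d_0\,\mathcal E(u)$. Thus $m'(O)\le\Lambda^2d_0\,m(O)$ for all $O$. By symmetry,
$$(\Lambda^2d_0)^{-1}\mathcal E\le\mathcal E'\le\Lambda^2d_0\,\mathcal E.\tag{6.3}$$

### 6.4. Any two limits are proportional

Let $a\le b$ be the best deterministic constants such that $a\mathcal E\le\mathcal E'\le b\mathcal E$ almost surely. We assume that $a<b$ and derive a contradiction. The key point is that the two bounds cannot both be attained. Put $\mathbb A:=\{1/2<|y|<4\}$.

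**Lemma 6.4.** *Let $\mathcal E,\mathcal E'\in\mathfrak S$ satisfy $a\mathcal E\le\mathcal E'\le b\mathcal E$ with $a<b$. Then one of the following events has probability zero:*

(i) *some non-constant $f\in\mathcal F_{\rm loc}(\mathbb A)$ satisfies $\mu'_f=a\mu_f$;*

(ii) *some $u$, harmonic in $\mathbb A$ for $e^\varphi\mathcal E$ with $\varphi$ continuous, satisfies $\mu'_u=b\mu_u\ne0$.*

*Proof.* For a disc $V$, let $\mathcal K(V)$ be the set of $w\in\mathcal F$ with $\mu'_w=a\mu_w$ on $V$. Since $\mu'-a\mu$ is non-negative and obeys the chain rule, $\mathcal K(V)$ is an algebra. Let $\overline{\mathcal K}(V)$ be its closure in $C(\bar V)$. It contains the constants.

This algebra does not change when both forms are multiplied by $e^{-h_j}$. By (b) and Kolmogorov's zero–one law, the distance from any fixed function to $\overline{\mathcal K}(V)$ is almost surely constant. So $\overline{\mathcal K}(V)$ is deterministic. By (a), it is covariant under translations and quarter turns.

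Suppose that (i) has positive probability. Then we can fix a continuous function $f$, non-constant on a disc $D$, with the following property. For all small $s$, and all $x$ in a fixed neighbourhood of $\bar D$, the functions $f(x+\cdot)$ and $f(x+i\,\cdot)$ belong to $\overline{\mathcal K}(B(0,s))$. Here we identify $\mathbb R^2$ with $\mathbb C$.

If these functions did not separate two points $y\neq y'$ of $\overline{B(0,s)}$, then $f$ would have the periods $y-y'$ and $i(y-y')$ near $D$. For small $s$ this contradicts the continuity of the non-constant function $f$. By the Stone–Weierstrass theorem, $\overline{\mathcal K}(V)=C(\bar V)$ for every small disc $V$.

Now let $u$ be as in (ii). Take a small rational disc $V$ with closure in $\mathbb A$, and $w\in\mathcal K(V)$. The Cauchy–Schwarz inequality for $b\mu-\mu'$ and for $\mu'-a\mu$ gives
$$b\mu_{u,w}=\mu'_{u,w}=a\mu_{u,w}\quad\text{on }V.$$
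So $\mu_{u,w}=0$ on $V$. For $g\in\mathcal F\cap C_c(V)$, testing the harmonicity of $u$ against $gw$ yields $\int e^\varphi w\,d\mu_{u,g}=0$. By density this holds for every continuous $w$, in particular for $w=u$. Testing against $gu$ then gives $\int e^\varphi g\,d\mu_u=0$. Thus $\mu_u=0$, a contradiction. $\square$

We turn this into a quantitative statement. Put $\sigma_0:=1/(4d_0(2+2\Lambda^2))$. Let $\mathcal G_T(x,j)$ be the following event. For every $\varphi$ that vanishes at $x$ and satisfies the bound (3.3), and every $u$ harmonic in $x+r_j\mathbb A$ for $e^{\varphi-h_j}\mathcal E$,
$$\tilde\mu_u(\{r_j\le|y-x|\le3r_j\})\le\sigma_0\,\tilde\mu_u(x+r_j\mathbb A)+T\,(b\tilde\mu_u-\tilde\mu'_u)(x+r_j\mathbb A).\tag{6.4}$$
Here the tilde denotes multiplication by $e^{\varphi-h_j}$. Define $\mathcal G'_T(x,j)$ in the same way, with $(\mathcal E',\mathcal E,1/a)$ in place of $(\mathcal E,\mathcal E',b)$. By (b) and Lemma 6.3 these events are $(x,j)$-local. By (a) their probabilities do not depend on $x$.

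*We claim that there is $T$ such that, for every $j$, one of $\mathcal G_T(0,j)$ and $\mathcal G'_T(0,j)$ has probability at least $1-p$.*

Suppose not. Then for $T=i$, both events fail with probability greater than $p$ at some scale $j_i$. We dilate to unit scale, using (b). By (c), we may assume that the resulting pairs $(\mathcal E_i,\mathcal E_i')$ almost surely $\Gamma$-converge to a pair in $\mathfrak S$. The limit pair satisfies the bounds with the same $a$ and $b$.

Take $Z_0$ large. With probability at least $p/2$, for infinitely many $i$, the first event fails while $\mathcal E_i$ is a limit of networks with $Z\le Z_0$. Normalize the offending function $u_i$ by $\tilde\mu_{u_i}(\mathbb A)=1$. Then
$$\tilde\mu_{u_i}(\{1\le|y|\le3\})>\sigma_0,\qquad(b\tilde\mu_{u_i}-\tilde\mu'_{u_i})(\mathbb A)\le1/i .$$
By Lemma 6.2(iii), after subtracting constants and passing to a subsequence, $u_i\to u$ and $\varphi_i\to\varphi$ locally uniformly.

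The sequence $(u_i)$ is harmonic, hence optimal, for the forms $e^{\varphi_i}\mathcal E_i$. By the Cauchy–Schwarz inequality for $b\tilde\mu-\tilde\mu'$, it is also optimal for $e^{\varphi_i}\mathcal E'_i$. Lemma 6.1 shows that $u$ realizes event (ii) of Lemma 6.4 for the limit pair.

In the same way, the failure of the second event realizes (i) with positive probability. This contradicts Lemma 6.4, and proves the claim.

By symmetry, we may assume that for infinitely many $J$, at least half of the scales $j\in\mathcal S_J$ satisfy $\mathbf P(\mathcal G_T(0,j))\ge1-p$. We apply Lemma 3.3(i), using the sure event at the other scales. Almost surely, for all large such $J$, the event $\mathcal G_T(x,j)$ holds at $9J/20$ scales or more, for every $x\in\mathcal X_J$.

Take $u$ and $\nu$ as in Section 6.3. By Lemmas 6.2(ii) and 6.1(iii), $u$ is harmonic in an open set that contains a compact set $K\subset\operatorname{supp}u$ with $\mu_u(K)\ge\mathcal E(u)/2$.

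Every $x\in\mathcal X_J$ near $K$ has a scale that is good and doubling, and at which $\mathcal G_T$ holds. At such a scale we may take $\varphi=h_j-h_j(x)$, so (6.4) holds without tildes. Choose disjoint discs $B(x_i,4s_i)$ at such scales, with the discs $B(x_i,12s_i)$ covering $K$. By doubling, (6.2) and (6.4),
$$\tfrac12\mathcal E(u)\le d_0\sum_i\nu(B(x_i,s_i))\le\frac1{4\sigma_0}\Big(\sigma_0\mathcal E(u)+T\big(b\mathcal E(u)-\mathcal E'(u)\big)\Big)+O(\alpha).$$
Letting $\alpha\to0$, we obtain $\mathcal E'(u)\le(b-\sigma_0/T)\,\mathcal E(u)$. Hence $m'(O)\le(b-\sigma_0/T)\,m(O)$ for every $O$. This contradicts the minimality of $b$. We conclude that $a=b$.

It remains to normalize. Fix $\mathcal E_*\in\mathfrak S$ and an obstacle $O_0$ that does not contain $0$. Let $F(m):=m/(1+m)$, and define $\lambda_N$ for large $N$ by
$$\mathbf EF\big(m_N(O_0)/\lambda_N\big)=\mathbf EF\big(m_*(O_0)\big).$$
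Every subsequential limit is $\lambda\mathcal E_*$ for a constant $\lambda$ bounded as in (6.3). Along that subsequence, necessarily $\lambda_N\to\lambda$. So $\lambda_N$ is bounded above and below, and the normalized networks converge to $\mathcal E_*$. By Lemma 6.1(ii), the proposition holds with $\mathcal E:=e^{\zeta_{-1}}\mathcal E_*$. $\square$
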